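\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\ol}{\overline}
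\newcommand{\ep}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The average rank of elliptic curves with rational $2$-torsion]{The average rank of elliptic curves with a rational\\ $2$-torsion point ordered by discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study the ranks of elliptic curves over $\bQ$ having a rational point of order two. We shall prove unconditionally that their average rank is bounded when they are ordered by minimal discriminant, and in fact that the average of $\kappa^{\mathrm{rank}}$ is bounded for $1<\kappa<3/2$. When they are ordered by height, we shall bound the average of $\kappa^{\mathrm{rank}}$ for every $\kappa$, which was previously known for $\kappa\leq3$. The same then follows for the ordering by conductor, under a hypothesis implied by Vojta's conjecture. Our method is to attach pairs of binary quadratic forms and ideals in prescribed ray classes to rational points, and then to count these objects.
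\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By counting binary quartic forms, Bhargava and Shankar \cite{BS} proved that elliptic curves $E/\bQ$ have bounded average rank when ordered by their naive height $H(E)$. One would like to know the same when they are ordered by minimal discriminant $\Delta_E$ or by conductor $N_E$. The first obstacle is that a curve of small discriminant may have very large height, which happens when its $j$-invariant is large. Shankar, Shankar, and Wang \cite{SSW} bounded the average rank in certain families ordered by conductor, but they set such curves aside by requiring that $|j(E)|\ll\log|\Delta_E|$. For the family of all elliptic curves, even the asymptotic count by discriminant is known only conditionally; see the work of Chan and Koymans \cite{CK}.

Let $\cE$ denote the set of isomorphism classes of elliptic curves over $\bQ$ having a rational point of order two. These are the curves with a model
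\[E_{a,b}:y^2=x(x^2+ax+b),\mbox{ where }a,b\in\bZ\mbox{ and }b(a^2-4b)\neq0,\]
whose discriminant is $16b^2(a^2-4b)$. Tsang and Xiao \cite[Theorem 1.9]{TX} counted these models by discriminant, and it follows from their work that
\begin{equation}\label{count}\#\{E\in\cE:|\Delta_E|\leq X\}\asymp X^{1/2}\log X.\end{equation}
An asymptotic formula in terms of the minimal discriminant is given by Barquero-Sanchez \cite[Theorem 1.1]{Bar}. Only $O(X^{1/2})$ of these curves have height $O(X)$. The logarithm in (\ref{count}) comes from the long and thin boxes
\begin{equation}\label{boxes}|a|\ll X^{1/2}/B\mbox{ and }|b|\asymp B,\mbox{ where }1\leq B\leq X^{1/3},\end{equation}
each of which contains about $X^{1/2}$ curves. In this family, then, the curves of large $j$-invariant are the majority and cannot be set aside. The main purpose of this paper is to bound their ranks. We shall prove:

\begin{theorem}\label{disc thm}Let $1<\kappa<3/2$. For $X\geq2$, we have
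\[\sum_{\substack{E\in\cE\\|\Delta_E|\leq X}}\kappa^{\rk E(\bQ)}\ll_\kappa X^{1/2}\log X.\]
In particular, when the curves in $\cE$ are ordered by minimal discriminant, their average rank is bounded, and the proportion having rank at least $r$ is $O_\kappa(\kappa^{-r})$.
\end{theorem}

\begin{remark}Theorem \ref{disc thm} remains true if $\cE$ is replaced by the set of all elliptic curves over $\bQ$ with non-trivial torsion. Indeed, those whose torsion subgroup has odd order greater than one number $O(X^{1/3}\log X)$ by \cite[Theorem 1.1]{Bar}, and descent by an isogeny gives $\rk E(\bQ)\ll1+\omega(\Delta_E)$ for each of them. Here and below $\omega(\cdot)$ is the number of distinct prime divisors.
\end{remark}

The closest earlier results concern other orderings. Bhargava and Ho \cite{BH} showed that when the curves $E_{a,b}$ are ordered by height, their $3$-Selmer groups have average size $4$. By adapting their method, Xiao \cite[Theorem 1.2]{Xiao} bounded this average for the ordering by $|b(a^2-4b)|$, for curves with good reduction at $2$ and $3$. In both orderings $b$ is typically of size $a^2$, which is not so in (\ref{boxes}). Note also that one cannot proceed by bounding the average size of the $2$-Selmer group, for Klagsbrun and Lemke Oliver \cite{KLO} showed that it is unbounded in this family already for the ordering by height.

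Our method also gives new information in the ordering by height:

\begin{theorem}\label{height thm}Let $\kappa>1$ be arbitrary. For $H\geq1$, we have
\[\sum_{\substack{|a|\leq H,\ |b|\leq H^2\\ b(a^2-4b)\neq0}}\kappa^{\rk E_{a,b}(\bQ)}\ll_\kappa H^3.\]
\end{theorem}

The theorem of Bhargava and Ho yields this for $\kappa\leq3$, and so shows that a proportion $O(3^{-r})$ of the curves have rank at least $r$. By Theorem \ref{height thm}, this proportion decays faster than any exponential. Bounds for all exponential moments of the rank are known in families of quadratic twists, beginning with the work of Heath-Brown \cite{HB}. See Koymans-Pagano-Sofos \cite{KPS} and Koymans-Smith \cite{KS} for twists by polynomial values and for other families in which some torsion module $E[\ell]$ is constant. In our family the module $E[2]$ varies, and the moments of the $2$-Selmer group are unbounded.

Because $\kappa$ is arbitrary, Theorem \ref{height thm} may be applied to rather sparse sets of curves, and this lets us pass to the conductor. Consider the hypothesis
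\begin{equation}\label{HM}\sum_{E/\bQ,\ j(E)\neq0,1728}H(E)^{1/6}N_E^{-s}<\infty\mbox{ for all }s>1,\end{equation}
which Jeong, Oh, and Park have deduced from a form of Vojta's conjecture; see \cite[Section 1.4]{Bar}.

\begin{theorem}\label{cond thm}Let $\kappa>1$ be arbitrary. For $X\geq2$, we have unconditionally
\[\sum_{\substack{E\in\cE,\ N_E\leq X\\ H(E)\leq X^{3/2+1/40}}}\kappa^{\rk E(\bQ)}\ll_\kappa X^{3/4}.\]
If (\ref{HM}) holds, then the same is true without the condition on $H(E)$.
\end{theorem}

The number of terms in this sum is $\gg X^{3/4}$ by \cite[Theorem 1.3]{Bar}, so this is again a bound for the average.

\begin{remark}We do not obtain useful numerical values for the implied constants. The restriction $\kappa<3/2$ in Theorem \ref{disc thm} comes from the boxes (\ref{boxes}) with $B$ very small, in which we treat most prime factors of $a^2-4b$ trivially. We expect that it is unnecessary.
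\end{remark}

\subsection{Structure of the argument}

Throughout, we write $c=a^2-4b$, and all pairs $(a,b)$ are understood to satisfy $bc\neq0$. Let $r(a,b)$ be the rank of $E_{a,b}(\bQ)$, and let $G(a,b)$ be the image of the homomorphism
\[E_{a,b}(\bQ)\longrightarrow\bQ^\times/\bQ^{\times2};\hspace{1em}(x,y)\mapsto x,\hspace{1em}(0,0)\mapsto b.\]
Each of its elements is represented by a square-free divisor of $b$. The curve $E_{-2a,c}$ is $2$-isogenous to $E_{a,b}$, and we have
\begin{equation}\label{rank formula}2^{r(a,b)+2}=|G(a,b)|\cdot|G(-2a,c)|;\end{equation}
see \cite[Chapter III]{ST}. Observe that the map $(a,b)\mapsto(-2a,c)$ replaces $(b,c)$ by $(c,16b)$. In the boxes (\ref{boxes}), the number $b$ is small and $c$ is large, so the two factors in (\ref{rank formula}) call for different treatments.

For the first factor, we use that the binary quartic forms arising in a $2$-descent on $E_{a,b}$ are compositions of binary quadratic forms (see \cite[Theorem 2.3]{TX} and Remark \ref{quartic remark}). In this way, a rational point gives a pair of quadratic forms, each representing a square, whose discriminants multiply to $16b$. We shall count such pairs in Section \ref{pairs section} by counting lattice points in the hyperbolic plane. Genus theory saves a factor $2^{\omega(b)}$, which pays for the number of factorizations of $b$. The skewness of the boxes is an advantage here, because it makes the hyperbolic discs large.

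For the second factor, we need to bound $G(a,b)$ when $c$ runs over a full interval. We shall show that $k$ independent elements of $G(a,b)$ give an ideal of norm $|c|$ in a multiquadratic field, lying in a prescribed coset of a ray class group. In Section \ref{moment section}, we count these ideals and so bound all moments of $|G(a,b)|$, up to the contribution of the very large prime factors of $b$. As in \cite{KPS} and \cite{KS}, following a method that goes back to Erd\H{o}s \cite{Erd}, we keep track only of the small prime factors of $b$ and discard the others.

Both constructions are given in Section \ref{algebra section}, and the three theorems are deduced in Section \ref{final section}.

\section{Rational points, pairs of binary quadratic forms, and ray classes}\label{algebra section}

Write $[h_2,h_1,h_0]$ for the form $h=h_2x_1^2+2h_1x_1x_2+h_0x_2^2$, and put
\[\delta(h)=h_1^2-h_2h_0\mbox{ and }\langle h,q\rangle=h_2q_0-2h_1q_1+h_0q_2.\]
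These are invariant under $\SL_2$, and for scalars $s,t$ we have
\begin{equation}\label{pencil}\delta(sh+tq)=\delta(h)s^2-\langle h,q\rangle st+\delta(q)t^2.\end{equation}

\begin{definition}Let $\cS$ be the set of forms $h=[h_2,h_1,h_0]$ with $h_i\in\bZ$ such that $\delta(h)$ is not a square and $h$ represents a non-zero square. Let $\nu(a,b)$ be the number of $\SL_2(\bZ)$-orbits of pairs $(h,q)\in\cS\times\cS$ with
\[\langle h,q\rangle=a\mbox{ and }\delta(h)\delta(q)=b.\]
\end{definition}

\begin{theorem}\label{pair thm}We have $2^{r(a,b)}\leq\max\{\nu(a,b),|G(-2a,c)|\}$.
\end{theorem}

Next, let $n>1$ be odd and square-free. We call a divisor $D$ of $n$ \emph{admissible} if $D>1$ and $D\equiv1\pmod8$. The field $K_D=\bQ(\sqrt D)$ is then unramified outside $n$. We denote its conjugation by a bar, and norms to $\bQ$ by $\Nm$. Congruences between elements of a number field are understood locally at the primes dividing the modulus.

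\begin{definition}Let $\Cl_D(n)$ be the group of fractional ideals of $K_D$ coprime to $n$, modulo the subgroup of ideals of the shape
\[(\xi)(\fa/\ol\fa)^2,\mbox{ where }\xi\equiv1\ (\mathrm{mod}\ n)\mbox{ and $\fa$ is coprime to }n.\]
It is a quotient of the ray class group of $K_D$ modulo $n$.
\end{definition}

\begin{theorem}\label{ray thm}Let $a$ be coprime to $n$ and let $D$ be an admissible divisor of $n$. There is a class $\cC_D\in\Cl_D(n)$, depending only on $a,n,$ and $D$, with the following property. If every prime factor of $n$ divides $b$ exactly once, $r(a,b)\geq1$, and $D\in G(a,b)$, then $\cC_D$ contains an integral ideal of norm $|c|$.
\end{theorem}

The strength of this condition, when imposed for several $D$ at once, is measured by the next result.

\begin{theorem}\label{index thm}Let $D_1,\dots,D_k$ be admissible divisors of $n$ which are independent modulo squares, and put $F=\bQ(\sqrt{D_1},\dots,\sqrt{D_k})$. On the fractional ideals of $F$ coprime to $n$, define
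\[\Phi(\fA)=(\Nm_{F/K_{D_i}}\fA)_{i}\in\prod_{i=1}^k\Cl_{D_i}(n).\]
Then, we have $|\im\Phi|\geq2^{k\omega(n)-(k+1)^2}\varphi(n)$.
\end{theorem}

Note that when $r(a,b)\geq1$, every class in $E_{a,b}(\bQ)/2E_{a,b}(\bQ)$ contains a point $(x,y)$ of infinite order, and for such a point $y\neq0$. We shall only use these points.

\subsection{Proof of Theorem \ref{pair thm}}

Put $E=E_{a,b}$ and $r=r(a,b)$. By (\ref{rank formula}), we may assume that $r\geq1$ and that $G(a,b)$ is not generated by $b$. Since $E(\bQ)/2E(\bQ)$ has at least $2^{r+1}$ elements, at least $2^r$ of them have image outside $\{1,b\}$ in $G(a,b)$. In each such class choose a point $(x,y)$ of infinite order, and write
\[x=Du^2/v^2\mbox{ and }b=DR,\]
where $D$ is square-free and $u,v$ are coprime positive integers. Neither of the integers $D,R$ is a square. The equation of $E$ gives
\begin{equation}\label{quartic}w^2=Du^4+au^2v^2+Rv^4\mbox{ for some }w\in\bZ.\end{equation}
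Choose $s,t\in\bZ$ with $su^2+tv^2=w$. Reducing (\ref{quartic}) modulo $v^2$ and $u^2$, we see that $v^2\mid s^2-D$ and $u^2\mid t^2-R$. Hence, the forms
\[h=\left[v^2,s,\frac{s^2-D}{v^2}\right]\mbox{ and }q=\left[u^2,-t,\frac{t^2-R}{u^2}\right]\]
lie in $\cS$. They satisfy $\delta(h)=D$, $\delta(q)=R$, and
\[\langle h,q\rangle=\frac{(su^2+tv^2)^2-Du^4-Rv^4}{u^2v^2}=a.\]

It remains to show that the orbit of $(h,q)$ determines the class of the point. It determines $x$ modulo squares because $\delta(h)=D$. Let $\theta$ be either root of $T^2+aT+b$. By (\ref{pencil}), we have
\[\delta(Dq-\theta h)=D(\theta^2+a\theta+b)=0,\]
and the leading coefficient of $Dq-\theta h$ is $v^2(x-\theta)\neq0$. This form is therefore $x-\theta$ times the square of a linear form over $\bQ(\theta)$, and so the orbit determines $x-\theta$ modulo $\bQ(\theta)^{\times2}$. We have now recovered the class of $x-T$ modulo squares in $\bQ[T]/(T^3+aT^2+bT)$. This is the usual $2$-descent map, whose kernel is $2E(\bQ)$ by \cite[Section 15]{Cas}, and the theorem follows.\qed

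\begin{remark}\label{quartic remark}The pair $(h,q)$ defines the genus one curve $h=V^2$, $q=U^2$. If we parametrize the conic $q=U^2$ by binary quadratic forms, with $(x_1,x_2)=(f,g)$ say, then this curve becomes $V^2=h(f,g)$. By \cite[Proposition 2.1 and Theorem 2.3]{TX}, compositions $h(f,g)$ account for all integral and irreducible binary quartic forms whose Galois group is contained in $D_4$. The pair $(h,q)$ records this decomposition in a way that is symmetric in $D$ and $R$.
\end{remark}

\subsection{Proof of Theorem \ref{ray thm}}

Let $b$ be as in the statement, and let $(x,y)\in E_{a,b}(\bQ)$ be of infinite order with $x\in D\bQ^{\times2}$. Put
\[\xi=2x+a+2y/\sqrt x\in K_D,\mbox{ so that }\xi+\ol\xi=4x+2a\mbox{ and }\xi\ol\xi=c.\]
The denominator of $x$ is a square, whence so is that of $4x+2a$. If $v_p(4x+2a)=-2j<0$, then the Newton polygon of $\xi$ shows that $p$ splits as $\fp\ol\fp$, with $v_\fp(\xi)=-2j$ and $v_{\ol\fp}(\xi)=2j+v_p(c)$. At all other primes $\xi$ is integral. Taking $\fa$ to be the product of these $\fp^j$, we see that
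\[\fc=(\xi)(\fa/\ol\fa)^2\]
is an integral ideal of norm $|c|$. It is coprime to $n$ because $c\equiv a^2\pmod n$. We must show that its class does not depend on $b$ or on the point.

Let $p\mid n$. There is $\gamma\in\bZ_p$ with $\gamma^2=c$ and $\gamma\equiv a\pmod p$. Then
\[y^2=x(x-\theta)(x-\theta'),\mbox{ where }\theta=\frac{-a+\gamma}2\mbox{ and }\theta'=\frac{-a-\gamma}2.\]
Here $\theta'\equiv-a\pmod p$, and $v_p(\theta)=1$ since $\theta\theta'=b$. If $v_p(x)\leq0$, then $p\nmid D$. In this case $x(x-\theta)$ is a square in $\bQ_p$, and hence so is $x-\theta'$. If $v_p(x)>0$, then $x-\theta'\equiv a\pmod p$. In this case $v_p(x)+v_p(x-\theta)$ is even, which forces $v_p(x)$ to be odd, and so $p\mid D$. Now, the element $w=1+\xi/\gamma$ of $K_D\otimes\bQ_p$ satisfies
\[\Nm w=2+\frac{4x+2a}{\gamma}=\frac{4(x-\theta')}{\gamma}\neq0\mbox{ and }w/\ol w=\xi/\gamma.\]
We conclude that
\begin{equation}\label{spinor}\Nm w\in a\bQ_p^{\times2}\mbox{ if }p\nmid D,\mbox{ and }\Nm w\in\bQ_p^{\times2}\mbox{ if }p\mid D.\end{equation}

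Let starred letters refer to a second choice of $b$ and of the point. By (\ref{spinor}), we have $\Nm(w/w^*)=m^2$ for some $m\in\bQ_p^\times$, so by Hilbert's Theorem 90 we may write $w/w^*=m\eta_p/\ol{\eta_p}$ with $\eta_p\in(K_D\otimes\bQ_p)^\times$. This gives
\[\xi/\xi^*=(\gamma/\gamma^*)(\eta_p/\ol{\eta_p})^2,\mbox{ where }\gamma/\gamma^*\equiv1\ (\mathrm{mod}\ p).\]
Choose $\eta\in K_D^\times$ close to $\eta_p$ for every $p\mid n$. Then $\xi_0=(\xi/\xi^*)(\ol\eta/\eta)^2$ is congruent to $1$ modulo $n$, and
\[\fc/\fc^*=(\xi_0)(\fe/\ol\fe)^2,\mbox{ where }\fe=(\eta)\fa/\fa^*.\]
This equation shows that $\fe/\ol\fe$ is coprime to $n$, so it is unchanged if we delete from $\fe$ the primes above $n$. Hence $\fc$ and $\fc^*$ have the same class in $\Cl_D(n)$.\qed

\subsection{Proof of Theorem \ref{index thm}}

Let $U\subset(\bZ/n\bZ)^\times$ be the group of norms of ideals of $F$ coprime to $n$. By quadratic reciprocity and Dirichlet's theorem, it contains every class $t$ with $(t/D_i)=1$ for all $i$, so $|U|\geq2^{-k}\varphi(n)$. The norm induces a homomorphism $\Cl_{D_1}(n)\to(\bZ/n\bZ)^\times/\{\pm1\}$. Applying it to the first coordinate, we get a homomorphism $\pi$ on $\im\Phi$ whose image has order at least $2^{-k-1}\varphi(n)$.

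Let $\sigma_j$ be the automorphism of $F$ which negates $\sqrt{D_j}$ and fixes the other $\sqrt{D_i}$. For an ideal $\fB$ of $F$ coprime to $n$, the element $\Phi(\fB/\sigma_j\fB)$ lies in $\ker\pi$. Its $i$-th coordinate is trivial for $i\neq j$, and its $j$-th coordinate is the class of $\fb/\ol\fb$, where $\fb=\Nm_{F/K_{D_j}}\fB$. It therefore suffices to show that for each $j$ this class takes at least $2^{\omega(n)-k-1}$ values.

Suppose that it is trivial, say $\fb/\ol\fb=(\xi)(\fa/\ol\fa)^2$ with $\xi\equiv1\pmod n$ and $\fa$ coprime to $n$. Then $\Nm\xi=\pm1$, and the congruence forces $\Nm\xi=1$. Thus $\xi=\eta/\ol\eta$ for $\eta=1+\xi\equiv2\pmod n$. The ideal $\fb(\eta)^{-1}\fa^{-2}$ is invariant under conjugation and coprime to all ramified primes, so it is generated by a rational number. Taking norms, we see that $\Nm\fB=\Nm\fb$ lies in $\pm(\bZ/n\bZ)^{\times2}$, a group of order at most $2^{1-\omega(n)}\varphi(n)$. The kernel of $\fB\mapsto\Phi(\fB/\sigma_j\fB)$ hence has index at least
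\[\frac{|U|}{2^{1-\omega(n)}\varphi(n)}\geq2^{\omega(n)-k-1},\]
as required.\qed

\section{The number of pairs of binary quadratic forms having bounded invariants}\label{pairs section}

In this section, we shall show that $\nu(a,b)$ is bounded on average in long and thin boxes.

\begin{theorem}\label{nu thm}For $1\leq B\leq A^2$, we have
\[\sum_{|a|\leq A,\ |b|\leq B}\nu(a,b)\ll AB+A^{1/2}B^{5/4}\log2B.\]
\end{theorem}

\subsection{A weighted average of $L$-values}

For square-free $d\neq1$, write $L(d)=L(1,\chi)$, where $\chi$ is the quadratic character attached to $\bQ(\sqrt d)$. We shall require two known results. The first is due to Granville and Soundararajan \cite[Proposition 2.2]{GS}: there is an absolute constant $C$ such that all but $O(V^{1/2})$ primitive characters $\chi$ of conductor at most $V$ satisfy
\begin{equation}\label{GS bound}|L(1,\chi)|\ll\prod_{p\leq(\log V)^C}\left|1-\chi(p)/p\right|^{-1}.\end{equation}
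The second is a case of Shiu's theorem \cite{Shiu}: for $f(m)=2^{-\omega(m)}$ or $f(m)=2^{-\omega(m)}(m/\varphi(m))^4$, we have
\begin{equation}\label{Shiu bound}\sum_{\substack{m\leq V\\ m\equiv t\ (\mathrm{mod}\ Q)}}f(m)\ll\frac{V}{\varphi(Q)(\log2V)^{1/2}}\exp\Big(-\sum_{p\mid Q}\frac1{2p}\Big)\end{equation}
whenever $Q\leq V^{1/2}$ and $\gcd(t,Q)=1$.

\begin{lemma}\label{L lemma}For $\ell>0$ and $U\geq1$, summing over square-free $d\neq1$, we have
\[\sum_{|d|\leq U}2^{-\omega(d)}L(d)^\ell\ll_\ell U(\log2U)^{-1/2}.\]
\end{lemma}

\begin{proof}We may assume that $U$ is large. Let $Q$ be the product of the odd primes up to $(\log U)/10$, so that $Q\leq U^{1/5}$. By (\ref{GS bound}) and Mertens' theorem, we have
\[L(d)^\ell\ll_\ell W(d),\mbox{ where }W(d)=\exp\Big(\ell\sum_{p\mid Q}\frac1p\Big(\frac dp\Big)\Big),\]
with $O(U^{1/2})$ exceptions. These are negligible since $L(d)\ll\log U$. Write $d=\pm d_0m$ with $d_0=\gcd(d,Q)$, so that $m$ is coprime to $Q$. Once the sign and $d_0$ are fixed, the value $W(d)$ depends only on $m$ modulo $Q$, and its mean over the reduced classes is $\prod_{p\mid Q/d_0}\cosh(\ell/p)\ll_\ell1$. By (\ref{Shiu bound}) with $V=U/d_0$, the sum is then
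\[\ll_\ell\frac{U}{(\log U)^{1/2}}\exp\Big(-\sum_{p\mid Q}\frac1{2p}\Big)\sum_{d_0\mid Q}\frac{2^{-\omega(d_0)}}{d_0}\leq\frac U{(\log U)^{1/2}}.\qedhere\]
\end{proof}

\subsection{Points and geodesics in the hyperbolic plane}

Let $\bH$ be the upper half-plane with hyperbolic distance $\dist(\cdot,\cdot)$ and area $\mu$, and let $\cF$ be the standard fundamental domain for $\Gamma=\PSL_2(\bZ)$. For a real form $h$, let $C_h$ be the root of $h(z,1)$ in $\bH$ if $\delta(h)<0$, and the geodesic joining the two roots of $h$ if $\delta(h)>0$. We let $\Gamma$ act on forms in such a way that $C_{\gamma h}=\gamma C_h$. For each non-square $D\in\bZ$, define the $\Gamma$-invariant function
\[m_D(z)=\#\{h\in\cS:\delta(h)=D\mbox{ and }\dist(z,C_h)\leq1\}.\]

\begin{lemma}\label{mass lemma}Let $U\geq1$. Summing over non-square $D$, we have
\begin{enumerate}[(a)]
\item $\sum_{|D|\leq U}|D|^{-1/2}\int_\cF m_D\,d\mu\ll U(\log2U)^{-1/2}$;
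\item $\sum_{|D|\leq U}m_D(z)\ll U^{3/2}$, uniformly for $z\in\cF$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of (a)]Each orbit of forms $h$ contributes to $\int_\cF m_D\,d\mu$ the area of the $1$-neighbourhood of $C_h$ modulo the stabilizer of $h$. This is $O(1)$ if $D<0$, and is a constant times the length of the closed geodesic if $D>0$. That length depends only on the discriminant of the primitive part of $h$.

Write $D=dm^2$ with $d$ square-free, and $4D=\Delta f^2$ with $\Delta$ a fundamental discriminant, so that $f\in\{m,2m\}$. Then $h=(f/g)h'$ for some $g\mid f$, where $h'$ is primitive of discriminant $\Delta g^2$ and is not negative definite. By the class number formula for orders, the classes of all such $h'$ have total length, or total number if $D<0$, bounded by a constant times
\[|\Delta|^{1/2}gL(d)\prod_{p\mid g}(1+1/p)\ll|D|^{1/2}\tau(m)L(d),\]
where $\tau(\cdot)$ is the divisor function. These classes form the narrow class group of the order of conductor $g$. It maps onto the narrow class group of $\bQ(\sqrt d)$, sending each form to one equivalent to it over $\bQ$, and thence onto the group of genera, which has order $2^{\omega(\Delta)-1}$. The genus of a form of discriminant $\Delta$ is determined by any one non-zero number which it represents over $\bQ$. Since $h\in\cS$, the form $h'$ represents $f/g$ over $\bQ$, and so it lies in a single fibre of this homomorphism. Summing over $g$, we obtain
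\[\int_\cF m_D\,d\mu\ll|D|^{1/2}\tau(m)^22^{-\omega(d)}L(d).\]
The claim follows upon summing over $|d|\leq U/m^2$ by Lemma \ref{L lemma}, and then over $m$.
\end{proof}

\begin{proof}[Proof of (b)]Let $y$ be the imaginary part of $z$, so that $y\geq\sqrt3/2$ and $\dist(z,iy)\leq1$. The real forms with $\delta(h)=\pm1$ and $\dist(i,C_h)\leq2$ form a compact set. By scaling, every form being counted satisfies
\[|h_2|\ll U^{1/2}/y,\hspace{1em}|h_1|\ll U^{1/2},\hspace{1em}|h_0|\ll U^{1/2}y.\]
Since $\delta(h)$ is not a square, we also have $h_2\neq0$. There are thus $O(U^{3/2})$ such forms.
\end{proof}

\begin{lemma}\label{lattice lemma}Let $z,z'\in\cF$ have imaginary parts $y,y'$, and let $T\geq1$. Then
\[\#\{\gamma\in\Gamma:\dist(z,\gamma z')\leq\log T\}\ll T+(Tyy')^{1/2}.\]
\end{lemma}

\begin{proof}We may take $z=iy$ and $z'=iy'$, at the cost of multiplying $T$ by a constant. For $\gamma=\left(\begin{smallmatrix}\gamma_1&\gamma_2\\\gamma_3&\gamma_4\end{smallmatrix}\right)$, the condition then gives
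\[2\cosh\dist(z,\gamma z')=\gamma_1^2\frac{y'}y+\frac{\gamma_2^2}{yy'}+\gamma_3^2yy'+\gamma_4^2\frac y{y'}\ll T.\]
The matrices with $\gamma_1\gamma_3=0$ number $O((Tyy')^{1/2})$. For the others, the first column satisfies $|\gamma_1|\ll(Ty/y')^{1/2}$ and $|\gamma_3|\ll(T/yy')^{1/2}$, and these two bounds have product $T/y'$. The second column is determined up to adding multiples of the first, so the number of choices for it is
\[\ll1+\min\left\{\frac{(Tyy')^{1/2}}{|\gamma_1|},\frac{(Ty'/y)^{1/2}}{|\gamma_3|}\right\}\leq1+\frac{(Ty')^{1/2}}{|\gamma_1\gamma_3|^{1/2}}.\]
Summing over non-zero $\gamma_1$ and $\gamma_3$ gives $O(T/y'+T)=O(T)$.
\end{proof}

\subsection{Proof of Theorem \ref{nu thm}}

Fix non-squares $D,R$ with $|DR|\leq B$. Consider the pairs $(h,q)\in\cS\times\cS$ such that $\delta(h)=D$, $\delta(q)=R$, and $a=\langle h,q\rangle$ satisfies $|a|\leq A$ and $a^2\neq4DR$. Such a pair spans a non-degenerate plane in the space of forms, on which $\Gamma$ acts faithfully by special orthogonal transformations. Its stabilizer in $\Gamma$ is therefore trivial.

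We shall use the classical interpretation of $\langle h,q\rangle$ as a distance, as in \cite{GZ} for example. Put $\beta=|a|/(2|DR|^{1/2})$. If $DR<0$, then $\sinh\dist(C_h,C_q)=\beta$. If $DR>0$, then either $\cosh\dist(C_h,C_q)=\beta$, or $C_h$ and $C_q$ are geodesics which cross. In all cases there are points $z_0\in C_h$ and $z_0'\in C_q$ with $\cosh\dist(z_0,z_0')\leq1+\beta$. Put
\[T=30A/|DR|^{1/2}.\]
Since $|DR|\leq A^2$, any two points $z,z'$ in the discs of radius one about $z_0,z_0'$ satisfy
\[\dist(z,C_h)\leq1,\hspace{1em}\dist(z',C_q)\leq1,\hspace{1em}\dist(z,z')\leq\log T.\]
These three inequalities thus define a subset of $\bH\times\bH$ of measure $\gg1$. By unfolding and Lemma \ref{lattice lemma}, the number of orbits of our pairs is
\begin{align*}&\ll\int_\cF\int_\cF m_D(z)m_R(z')\,\#\{\gamma\in\Gamma:\dist(z,\gamma z')\leq\log T\}\,d\mu(z)d\mu(z')\\
&\ll Af_1(D)f_1(R)+A^{1/2}f_2(D)f_2(R),\end{align*}
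where we have put
\[f_1(D)=|D|^{-1/2}\int_\cF m_D\,d\mu\mbox{ and }f_2(D)=|D|^{-1/4}\int_\cF m_D(z)(\operatorname{Im}z)^{1/2}\,d\mu(z).\]

It remains to sum over $D$ and $R$. By symmetry, Lemma \ref{mass lemma} (a), and partial summation, we have
\[\sum_{|DR|\leq B}f_1(D)f_1(R)\ll\frac{B}{(\log2B)^{1/2}}\sum_{|D|\leq B^{1/2}}\frac{f_1(D)}{|D|}\ll B.\]
Since $(\operatorname{Im}z)^{1/2}$ is integrable over $\cF$, Lemma \ref{mass lemma} (b) gives $\sum_{|D|\leq U}f_2(D)\ll U^{5/4}$, whence
\[\sum_{|DR|\leq B}f_2(D)f_2(R)\ll B^{5/4}\sum_{|D|\leq B}\frac{f_2(D)}{|D|^{5/4}}\ll B^{5/4}\log2B.\]
This proves the theorem.\qed

\section{Moments of the image of the descent map}\label{moment section}

For $2\leq Y\leq A^2$, let us put
\[\cB(A,Y)=\{(a,b)\in\bZ^2:0<|a|\leq A,\ b\neq0,\ 0<|c|\leq Y\}.\]
This set has $O(AY)$ elements, all of which satisfy $|b|\leq A^2$. Write $\omega_Y(b)$ for the number of primes $p>Y$ dividing $b$. Our goal in this section is to prove:

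\begin{theorem}\label{moment thm}For every integer $k\geq1$, we have
\[\sum_{(a,b)\in\cB(A,Y)}\left(2^{-\omega_Y(b)}|G(a,b)|\right)^k\ll_kAY.\]
\end{theorem}

\begin{corollary}\label{moment cor}For $1<\kappa<\lambda<3/2$, we have
\[\sum_{(a,b)\in\cB(A,Y)}\kappa^{\dim G(a,b)}\ll_{\kappa,\lambda}AY\left(\frac{\log A}{\log Y}\right)^{2(\lambda-1)},\]
where the dimension is taken over $\bZ/2\bZ$.
\end{corollary}

\subsection{The subgroup supported on small primes}

\begin{definition}For $z>1$, let $n_z(a,b)$ be the product of the primes $p\leq z$ such that $p\nmid2a$ and $p$ divides $b$ exactly once. Let $G_z(a,b)$ be the subgroup of $G(a,b)$ formed by those classes which contain a positive divisor of $n_z(a,b)$ that is a square in $\bQ_2$, and also in $\bQ_p$ for every odd $p$ with $p^2\mid c$.
\end{definition}

We shall use Selberg's sieve in the following form; see \cite[Theorem 4.1]{HR}. Suppose that a set with non-negative weights has a marked subset for each prime in some set of primes $p<z$. Suppose also that for each square-free product $d$ of these primes, the intersection of the subsets with $p\mid d$ has weight $g(d)\cX+r_d$, where $g$ is multiplicative and $0\leq g(p)\leq1/p$. Then, the elements outside all of the subsets have weight
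\begin{equation}\label{sieve}\ll\cX\prod_p(1-g(p))+\sum_{d<z^2}3^{\omega(d)}|r_d|.\end{equation}

\begin{proposition}\label{small prop}Let $j,k\geq1$ be integers and $Y\geq2$. Put $Z=Y^{1/(20\cdot2^k)}$ and $z=Z^{1/j}$. For every integer $a\neq0$, we have
\[\sum_{\substack{b:\ |c|\leq Y\\ n_z(a,b)\leq Z}}|G_z(a,b)|^k\ll_kjY\frac{|a|}{\varphi(|a|)}.\]
\end{proposition}

\begin{proof}All implied constants may depend on $k$. The values of $b$ with $r(a,b)=0$ or $\dim G_z(a,b)<k$ contribute $O(Y)$. In particular, we may assume that $z\geq3$. For any other $b$, at least a quarter of the $k$-tuples in $G_z(a,b)$ are independent. It therefore suffices to bound the sum of
\[S(n,\mathbf D)=\#\{b:|c|\leq Y,\ r(a,b)\geq1,\ n_z(a,b)=n,\ D_1,\dots,D_k\in G_z(a,b)\}\]
over all square-free $1<n\leq Z$ coprime to $2a$, and all independent tuples $\mathbf D=(D_1,\dots,D_k)$ of admissible divisors of $n$. Fix $n$ and $\mathbf D$. Let $F$ and $\Phi$ be as in Theorem \ref{index thm}, put $M=2^k=[F:\bQ]$, and let $\cC=(\cC_{D_i})_i$ be given by Theorem \ref{ray thm}.

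First, we shall attach an ideal of $F$ to each $b$ counted by $S(n,\mathbf D)$. For each $i$, there is an integral ideal $\fc_i\in\cC_{D_i}$ of norm $|c|$. Every prime $p\mid c$ splits in $K_{D_i}$. Indeed, this is part of the definition of $G_z(a,b)$ if $p=2$ or $p^2\mid c$, and otherwise $p$ is unramified and is the norm of a prime factor of $\fc_i$. The primes of $F$ above $p$ then correspond bijectively to the $k$-tuples consisting of one prime above $p$ from each $K_{D_i}$. For each $i$, list the $v_p(c)$ prime factors of $\fc_i$ above $p$ with multiplicity, and take the primes of $F$ corresponding to the first entries of these lists, to the second entries, and so on. Multiplying them over all $p\mid c$, we obtain an integral ideal $\fA$ of $F$ such that
\begin{equation}\label{ideal}\Nm\fA=|c|\mbox{ and }\Phi(\fA)=\cC.\end{equation}
This ideal and the sign of $c$ determine $b$. We may assume that $\cC\in\im\Phi$, for otherwise $S(n,\mathbf D)=0$.

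Next, we shall count such ideals. Let $q$ be coprime to $2n$. On the ideals coprime to $nq$, the map
\[\fA\mapsto(\Phi(\fA),\Nm\fA\bmod q)\in\im\Phi\times(\bZ/q\bZ)^\times\]
factors through the narrow ray class group of $F$ modulo $nq$, and we claim that it is onto. Its first component is onto because every ray class modulo $n$ contains an ideal coprime to $q$. Moreover, the primes dividing $q$ are unramified in $F$, so every class in $(\bZ/q\bZ)^\times$ contains the norm of a totally positive $\alpha\equiv1\pmod n$, and $\Phi$ is trivial on $(\alpha)$. This gives the claim.

We may thus detect the two components by Hecke characters $\chi$ modulo $nq\infty$, exactly one of which is principal. The discriminant of $F$ is at most $n^M$, so the convexity bound \cite[Chapter 5]{IK} gives $L(1/2+it,\chi)\ll(nq)^M(2+|t|)^M$. Moving the Mellin integral of $\Gamma(s)Y^sL(s,\chi)$ to the line $\operatorname{Re}s=1/2$, we get for each $t\in(\bZ/q\bZ)^\times$ that
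\begin{equation}\label{ideal count}\sum_{\substack{\Phi(\fA)=\cC\\ \Nm\fA\equiv t\ (\mathrm{mod}\ q)}}\exp\left(-\frac{\Nm\fA}Y\right)=\frac{\cX}{\varphi(q)}\prod_{\fP\mid q}\left(1-\frac1{\Nm\fP}\right)+O\left((nq)^MY^{1/2}\right).\end{equation}
Here the sum is over integral ideals coprime to $n$. Writing $\rho_F$ for the residue of $\zeta_F(s)$ at $s=1$, by Theorem \ref{index thm} we have
\[\cX=\frac{\rho_FY}{|\im\Phi|}\prod_{\fP\mid n}\left(1-\frac1{\Nm\fP}\right)\ll\frac{\rho_FY}{2^{k\omega(n)}\varphi(n)}.\]

Now fix the sign $\epsilon$ of $c$. Since $n_z(a,b)=n$, no prime $p<z$ with $p\nmid2an$ divides $4b=a^2-\epsilon\Nm\fA$ exactly once. This excludes $p-1$ reduced classes for $\Nm\fA$ modulo $p^2$. By (\ref{ideal count}) with $q=d^2$, we may apply (\ref{sieve}) to these primes with
\[g(p)=\frac1p\prod_{\fP\mid p}\left(1-\frac1{\Nm\fP}\right)=\frac1p+O\left(\frac1{p^2}\right)\mbox{ and }r_d\ll d(nd^2)^MY^{1/2}.\]
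The ideals in (\ref{ideal}) have weight at least $\exp(-1)$, and so we obtain
\[S(n,\mathbf D)\ll\frac{Y}{\log z}\cdot\frac{|a|}{\varphi(|a|)}\cdot\frac{n\rho_F}{2^{k\omega(n)}\varphi(n)^2}+Z^{5M+5}Y^{1/2}.\]

Finally, we sum over $n$ and $\mathbf D$. There are $O(Z^2)$ terms, so the errors add up to $O(Z^{5M+7}Y^{1/2})=O(Y)$. The residue $\rho_F$ is the product of $L(D)$ over the $M-1$ quadratic subfields $K_D$ of $F$, and hence is at most the mean of $L(D)^{M-1}$ over them. Any given non-empty subproduct of the $D_i$ equals a given $D$ modulo squares for at most $2^{(k-1)\omega(n)}$ tuples. It follows that
\[\sum_{\mathbf D}2^{-k\omega(n)}\rho_F\leq2^{-\omega(n)}\sum_{1<D\mid n}L(D)^{M-1}.\]
Writing $n=Dm$, we deduce that
\[\sum_{n,\mathbf D}\frac{n\rho_F}{2^{k\omega(n)}\varphi(n)^2}\leq\Bigg(\sum_{m\leq Z}\frac{m}{2^{\omega(m)}\varphi(m)^2}\Bigg)\Bigg(\sum_{\substack{1<D\leq Z\\ D\text{ square-free}}}\frac{D\,L(D)^{M-1}}{2^{\omega(D)}\varphi(D)^2}\Bigg).\]
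Each factor is $O((\log Z)^{1/2})$, by (\ref{Shiu bound}) with $Q=1$, Lemma \ref{L lemma}, the Cauchy-Schwarz inequality, and partial summation. Since $\log Z/\log z=j$, the proposition follows.
\end{proof}

\subsection{The discarded primes}

Let $s(a,b)$ be the number of odd primes $p$ such that $p\mid\gcd(a,c)$, or $p^2\mid c$, or $p^2\mid b$.

\begin{lemma}\label{discard lemma}Let $C>1$. With $(a,b)$ running over $\cB(A,Y)$, the following hold.
\begin{enumerate}[(a)]
\item We have $\sum C^{s(a,b)}\ll_CAY$.
\item For any finite set $\cP$ of primes, we have
\[\sum C^{\#\{p\in\cP\,:\,p\mid b\}}\ll_CAY\exp\Big(2C^9\sum_{p\in\cP}\frac1p\Big).\]
\item For $1<Z\leq A^{1/2}$, $j\geq1$, and $z=Z^{1/j}$, the number of pairs with $n_z(a,b)>Z$ is $O(\exp(-j)AY)$.
\item For $1<\lambda<3/2$, we have $\sum\lambda^{\omega_Y(b)}\ll AY(\log A/\log Y)^{2(\lambda-1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}Let $d$ be square-free. By fixing $c$ and solving $a^2\equiv c$ modulo $d$ or $d^2$, we see that
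\begin{align}\label{level1}\#\{(a,b):d\mid b\}&\ll2^{\omega(d)}AY/d&&\mbox{for }d\leq A,\\
\label{level2}\#\{(a,b):d^2\mid b,\ \gcd(2a,d)=1\}&\ll2^{\omega(d)}AY/d^2&&\mbox{for }d\leq A^{1/2}.\end{align}
We also need an inequality in the style of van der Corput and Landreau \cite{Lan}. A square-free $m\leq A^2$ has at most eight prime factors exceeding $A^{1/4}$. Its other prime factors may be grouped into products of size at most $A^{1/2}$, all but one of which exceed $A^{1/4}$, and there are at most nine such products. Hence, we have
\begin{equation}\label{blocks}C^{\omega(m)}\leq C^8\sum_{d\mid m,\ d\leq A^{1/2}}C^{9\omega(d)}.\end{equation}

For (a), by H\"older's inequality we may treat the three kinds of primes separately. Since $ac\neq0$, there are $O(AY/d^2)$ pairs with $d\mid\gcd(a,c)$, and likewise with $d^2\mid c$. The identity $C^{\omega(m)}=\sum_{d\mid m}(C-1)^{\omega(d)}$ for square-free $m$ then deals with the first two kinds. For the third kind we may assume that $p\nmid a$, and we use (\ref{blocks}) and (\ref{level2}). Part (b) follows from (\ref{blocks}) and (\ref{level1}).

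For (c), suppose that $n_z(a,b)>Z$. Then $z\geq3$, and $n_z(a,b)$ has a divisor $m$ with $Z<m\leq Z^2\leq A$. Taking $\sigma=1/\log z$, we have
\[\exp(j)<m^\sigma=\sum_{d\mid m}\prod_{p\mid d}(p^\sigma-1)\leq\sum_{d\mid m}\prod_{p\mid d}\frac{2\log p}{\log z}.\]
By (\ref{level1}), the number of such pairs is therefore
\[\ll\exp(-j)AY\prod_{p\leq z}\left(1+\frac{4\log p}{p\log z}\right)\ll\exp(-j)AY.\]

For (d), let $m\leq A^2$ be the product of the primes $p>Y$ dividing $b$. The weights $(\lambda-1)^{\omega(d)}\lambda^{-\omega(m)}$ define a probability measure on the divisors $d$ of $m$, under which each prime occurs with probability $1-1/\lambda\leq1/3$. By Markov's inequality applied to $\log d$, we have $d\leq m^{1/2}$ with probability at least $1/3$, and so
\[\lambda^{\omega(m)}\leq3\sum_{d\mid m,\ d\leq A}(\lambda-1)^{\omega(d)}.\]
By (\ref{level1}), the sum is then $\ll AY\prod_{Y<p\leq A}(1+2(\lambda-1)/p)$. The claim follows from Mertens' theorem and the inequality $\log A/\log Y\geq1/2$.
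\end{proof}

\begin{proof}[Proof of Theorem \ref{moment thm}]Put $Z=Y^{1/(20\cdot2^{4k})}$, so that $1<Z\leq A^{1/2}$, and put $z_j=Z^{1/j}$. Let $\cB_j$ be the set of $(a,b)\in\cB(A,Y)$ for which $j$ is the least positive integer with $n_{z_j}(a,b)\leq Z$. These sets partition $\cB(A,Y)$, and Lemma \ref{discard lemma} (c) shows that
\[\#\cB_j\ll\exp(-j)AY.\]
Let $t_j(b)$ be the number of primes $p\mid b$ with $z_j<p\leq Y$. To cut out $G_{z_j}(a,b)$ from $G(a,b)$, we impose one linear condition for the sign, three at the prime $2$, one for each odd prime dividing $b$ but not $n_{z_j}(a,b)$, and one for each odd $p$ with $p^2\mid c$. It follows that
\[2^{-\omega_Y(b)}|G(a,b)|\leq2^{4+2s(a,b)+t_j(b)}|G_{z_j}(a,b)|.\]
The sum of $1/p$ over $z_j<p\leq Y$ is at most $\log j+O_k(1)$, and $|a|/\varphi(|a|)$ is bounded on average. Hence, Proposition \ref{small prop} with $4k$ in place of $k$, and Lemma \ref{discard lemma} (a) and (b), give
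\[\sum_{\cB_j}|G_{z_j}(a,b)|^{4k}\ll_kjAY,\hspace{1em}\sum_{\cB_j}2^{8ks(a,b)}\ll_kAY,\hspace{1em}\sum_{\cB_j}2^{4kt_j(b)}\ll_kj^{O_k(1)}AY.\]
By H\"older's inequality with four equal exponents, the set $\cB_j$ then contributes $\ll_kj^{O_k(1)}\exp(-j/4)AY$, and this is summable over $j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{moment cor}]Write $\kappa^{\dim G(a,b)}$ as $\kappa^{\omega_Y(b)}\cdot\kappa^{\dim G(a,b)-\omega_Y(b)}$, and apply H\"older's inequality with exponent $\log\lambda/\log\kappa$ on the first factor. The resulting sum is bounded by Lemma \ref{discard lemma} (d). Any fixed positive power of the second factor is at most $1+(2^{-\omega_Y(b)}|G(a,b)|)^k$ for a suitable $k$, and Theorem \ref{moment thm} applies.
\end{proof}

\section{Averaging the rank by discriminant, height, and conductor}\label{final section}

We are now ready to prove the theorems stated in the introduction. All implied constants may depend on $\kappa$. Note that (\ref{rank formula}) gives $r(a,b)\leq\omega(b)+\omega(c)$, and so
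\begin{equation}\label{trivial}\kappa^{r(a,b)}\ll_\ep|bc|^\ep\mbox{ for all }\ep>0.\end{equation}

\subsection{Proof of Theorem \ref{disc thm}}

Let $E\in\cE$. Completing the square in a minimal model gives an equation $y^2=f(x)$ of discriminant $2^{12}\Delta_E$, where $f$ is a monic integral cubic. Moving an integral root of $f$ to zero, we obtain a model $E_{a,b}$ with $b^2c=2^8\Delta_E$. It therefore suffices to bound the sum of $\kappa^{r(a,b)}$ over the pairs with $|b^2c|\leq X$.

If $|b|>X^{1/3}$, then $|c|<X^{1/3}$. The isogenous curve, given by $(a',b')=(-2a,c)$, has the same rank and satisfies $|b'^2c'|=16|bc^2|\leq16X$ and $|b'|<X^{1/3}$. After replacing $X$ by $16X$, we may thus assume that $|b|\leq X^{1/3}$. By (\ref{trivial}), the pairs with $a=0$ contribute $O_\ep(X^{1/3+\ep})$, and we omit them.

Let $B=2^i\leq2X^{1/3}$ with $i\geq0$, and consider the pairs with $B/2<|b|\leq B$. They satisfy
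\[a^2\leq4B+4X/B^2\leq A^2,\mbox{ where }A=6X^{1/2}/B.\]
In particular $4B\leq A^2$, and $(a,b)\mapsto(-2a,c)$ maps them injectively into $\cB(2A,16B)$. By Theorem \ref{pair thm}, we have
\[\kappa^{r(a,b)}\leq\nu(a,b)+\kappa^{\dim G(-2a,c)}.\]
Fix $\lambda$ with $\kappa<\lambda<3/2$. By Theorem \ref{nu thm} and Corollary \ref{moment cor}, these pairs contribute
\[\ll X^{1/2}+X^{1/4}B^{3/4}\log X+X^{1/2}\left(\frac{\log X}{i+1}\right)^{2(\lambda-1)}.\]
Since $B\leq2X^{1/3}$ and $2(\lambda-1)<1$, each of the three terms sums over $i$ to $O(X^{1/2}\log X)$. The last assertion of the theorem follows from (\ref{count}).\qed

\subsection{Proof of Theorem \ref{height thm}}

By (\ref{trivial}), the pairs with $a=0$ contribute $O_\ep(H^{2+\ep})$. For every other pair, both $(a,b)$ and $(-2a,c)$ lie in $\cB(4H,16H^2)$, and neither $b$ nor $c$ has a prime factor exceeding $16H^2$. Choose $k$ with $\kappa\leq2^k$. By (\ref{rank formula}), we have
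\[\kappa^{r(a,b)}\leq|G(a,b)|^{2k}+|G(-2a,c)|^{2k},\]
and the claim follows from Theorem \ref{moment thm}.\qed

\subsection{Proof of Theorem \ref{cond thm}}

For each $E\in\cE$, choose a model $E_{a,b}$ for which $\|E\|=\max\{|a|,|b|^{1/2}\}$ is least. Passing to and from a short Weierstrass equation, one sees that $\|E\|^6\asymp H(E)$. The pair $(a,b)$ is \emph{primitive} at every prime $p$, by which we mean that $p^2\nmid a$ or $p^4\nmid b$. For $T\geq1$, put $H=TX^{1/4}$ and
\[\cE_T=\{E\in\cE:N_E\leq X\mbox{ and }H/2<\|E\|\leq H\}.\]
The next lemma is of the same kind as the uniformity estimates in \cite{Xiao} and \cite{Bar}.

\begin{lemma}\label{tail lemma}For $1\leq T\leq X^{1/220}$, we have $\#\cE_T\ll X^{3/4}T^{-1/2}$.
\end{lemma}

\begin{proof}Define $I(a,b)=\prod_pp^{i_p}$, where $i_p=v_p(bc)$ for $p\leq3$, and
\[i_p=\max\{v_p(b)-1,0\}+\max\{v_p(c)-1,0\}\mbox{ for }p\geq5.\]
Our model is minimal at each $p\geq5$. Its reduction is multiplicative if $p$ divides exactly one of $b,c$, and is additive if $p$ divides both. It follows that $|bc|\leq I(a,b)N_E$.

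The number $I(a,b)$ is at most $36$ times the product of the powerful parts of $b$ and $c$. There are $O(VQ^{-1/2})$ non-zero integers of size at most $V$ whose powerful part exceeds $Q$. Hence, the curves in $\cE_T$ with $I(a,b)>T^{14}$ number $O(H^3T^{-7/2})=O(X^{3/4}T^{-1/2})$.

For $e\geq1$, we claim that the pairs which are primitive at $p$ and have $i_p\geq e$ have density $O(p^{-e-1})$. If $p\leq3$, then primitivity gives $\min\{v_p(b),v_p(c)\}\leq3$, so one of $b,c$ has valuation at least $e-3$. If $p\geq5$, then there are three cases.
\begin{itemize}
\item If $p\nmid a$, then $p^{e+1}$ divides $b$ or $c$.
\item If $v_p(a)=1$, then $\min\{v_p(b),v_p(c)\}=2$, and so $p^e$ divides $b$ or $c$.
\item If $p^2\mid a$, then $v_p(b)=v_p(c)\leq3$, and so $e\leq2v_p(b)-2\leq v_p(b)+1$.
\end{itemize}
The claim holds in each case, and the condition depends only on $(a,b)$ modulo $p^{4e}$. Thus, the primitive pairs with $I(a,b)=I$ lie in a set of classes modulo $I^4$ of density at most $I^{-1}\prod_{p\mid I}(C/p)$, where $C$ is an absolute constant.

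Now fix $I\leq T^{14}$. For a curve in $\cE_T$ with $I(a,b)=I$, we have $\max\{|b|,|c|\}\asymp H^2$ and $|bc|\leq IX$, whence
\[\min\{|b|,|c|\}\ll W,\mbox{ where }W=H^2\min\{1,IT^{-4}\}\leq H^2I^{7/8}T^{-7/2}.\]
For each $a$, this confines $b$ to two intervals of length $O(W)$. The bound on $T$ ensures that $I^4\leq H\leq W$. The number of curves with $I(a,b)\leq T^{14}$ is therefore
\[\ll H^3T^{-7/2}\sum_{I\geq1}I^{-1/8}\prod_{p\mid I}\frac Cp\ll X^{3/4}T^{-1/2},\]
because the last sum is a convergent Euler product.
\end{proof}

By Theorem \ref{height thm}, the curves with $\|E\|\leq X^{1/4}$ contribute $O(X^{3/4})$. By H\"older's inequality, Lemma \ref{tail lemma}, and Theorem \ref{height thm} with $\kappa^8$ in place of $\kappa$, we have
\begin{equation}\label{Holder}\sum_{E\in\cE_T}\kappa^{\rk E(\bQ)}\ll\left(X^{3/4}T^{-1/2}\right)^{7/8}\left(X^{3/4}T^3\right)^{1/8}=X^{3/4}T^{-1/16}\end{equation}
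for $T\leq X^{1/220}$. The condition $H(E)\leq X^{3/2+1/40}$ forces $T\ll X^{1/240}$, so the first claim follows by summing over powers of two.

Finally, assume (\ref{HM}). The curves in $\cE$ with $j(E)=0$ or $1728$ are given by $y^2=x^3+d^3$ with $d$ square-free, or by $y^2=x^3+dx$ with $d$ free of fourth powers. Every prime $p\geq5$ dividing $d$ satisfies $p^2\mid N_E$, so these curves contribute $O_\ep(X^{1/2+\ep})$ by (\ref{trivial}), and we remove them from $\cE_T$. Then (\ref{HM}) with $s=1+1/440$ gives $TX^{1/4}\cdot\#\cE_T\ll X^{1+1/440}$, which is the bound of Lemma \ref{tail lemma} for $T>X^{1/220}$. Hence (\ref{Holder}) holds for all $T\geq1$, and the second claim follows.\qed

\end{document}
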